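\documentclass[12pt]{amsart}
\usepackage{amssym b}
\usepackage[headings]{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{conjecture}{Conjecture}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gb}{\mathfrak b}
\newcommand{\be}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
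\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Rh}{\mathrm{Rh}}
\newcommand{\Oc}{\mathrm{Oc}}

\begin{document}

\title[Skein Modules and Langlands Duality]{Skein Modules and Langlands Duality in Type A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Langlands duality conjecture for skein modules (of Ben-Zvi, Gunningham, Jordan and Safronov) for all semisimple groups of type A and all closed oriented 3-manifolds. In particular the generic $\SL_N$ and $\PGL_N$ skein modules have the same dimension for every $N$. We also prove the refinement that exchanges grading and twisting. The main step is a decomposition of the generic $\SL_N$ skein module according to the values of a Chern--Simons invariant.
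\end{abstract}

\maketitle

\addtocounter{section}{-1}

\section{Introduction}

Skein modules were introduced by Przytycki and Turaev to carry the Jones polynomial from the 3-sphere to other 3-manifolds (see \cite{Pr}). There is one for every semisimple group $G$, and it deforms the ring of functions on the $G$-character variety. For a closed manifold and a generic parameter its dimension is finite \cite{GJS}, but this number has been computed in few cases.

Ben-Zvi, Gunningham, Jordan and Safronov conjectured that the dimension does not change when $G$ is replaced by its Langlands dual. We prove this for every group of type A, without computing either side.

\subsection{Skein modules and the duality conjecture}

\subsubsection{The conjecture}
Throughout, $M$ is a closed connected oriented 3-manifold. The skein module $\Sk_G(M)$ is spanned by ribbon graphs in $M$ colored by the ribbon category $\mathrm{Rep}_q(G)$, modulo isotopy and the relations that hold in a ball. We use the standard ribbon structure, and the ground field is the field of rational functions in a suitable root of $q$. One gets the same dimension at every transcendental value of $q$. Let ${}^LG$ be the Langlands dual of $G$.

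\begin{conjecture}[{\cite[Conjecture 1.1]{Jo}}]\label{conj}
For every semisimple group $G$ one has $\dim\Sk_G(M)=\dim\Sk_{{}^LG}(M)$.
\end{conjecture}

A group of \emph{type A} is a quotient of $\tilde G=\prod_i\SL_{N_i}$ by a central subgroup. For example, the dual of $\SL_N/\mu_d$ is $\SL_N/\mu_{N/d}$.

\subsubsection{Grading and twisting}
The category $\mathrm{Rep}_q(\tilde G)$ is graded by $Z=\bigoplus\BZ/N_i$, the standard representation of each factor having degree 1. Put $\be(x)=\exp(2\pi ix)$, and give $Z$ the pairing $(k,l)=\be(\sum k_il_i/N_i)$. A ribbon graph with homogeneous colors is a 1-cycle with coefficients in $Z$.

Let $\gb$ be another such cycle. The \emph{twisted skein module} $\cS(M,\gb)$ of \cite{Jo} is spanned by $\tilde G$-graphs disjoint from $\gb$. We impose the skein relations in balls that miss $\gb$. We also set $\Gamma'=\nu\,\Gamma$ whenever an isotopy of $M$ takes $\Gamma$ to $\Gamma'$, where the root of unity $\nu$ is the intersection pairing of the track of the isotopy with $\gb$. This module is graded by $H_1(M;Z)$. If $\gb'-\gb=\partial F$, then multiplying each graph by its pairing with $F$ identifies the two twisted modules. So for $a,b\in H_1(M;Z)$ we may put
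$$d(a,b)=\text{dimension of the degree $a$ part of }\cS(M,\gb),\qquad [\gb]=b.$$
These numbers are finite, by \cite{GJS} and Proposition \ref{sectors} below.

\subsection{Main results}

\subsubsection{Langlands duality}

\begin{theorem}\label{main1}
Let $M$ be a closed oriented 3-manifold and $G$ a semisimple group of type A.

a) One has $\dim\Sk_G(M)=\dim\Sk_{{}^LG}(M)$. In particular $\dim\Sk_{\SL_N}(M)=\dim\Sk_{\PGL_N}(M)$ for all $N$.

b) One has $d(a,b)=d(-b,a)$ for all $a,b\in H_1(M;Z)$.
\end{theorem}

Conjecture \ref{conj} had been confirmed for special families of manifolds by calculating both dimensions; see \cite{Jo}, and \cite{GJV} for calculations on the 3-torus. Part b) is the electric--magnetic refinement proposed in \cite{Jo}. Park \cite{Pa} proposed an analytic candidate for the duality map. Pei \cite{Pe} argued on physical grounds that the duality often fails outside type A. Groups of other types are not treated here.

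\subsubsection{Two symmetries}
Let $\tilde G=\SL_N$, and let $\beta$ be the Bockstein map on $H^1(M;\BZ/N)$. Define $w\in H_1(M;\BZ/N)$ by
\begin{equation}\label{defw}
\be(\la x,w\ra/N)=(-1)^{(N-1)\la\beta x\cup x,[M]\ra},\qquad x\in H^1(M;\BZ/N).
\end{equation}
The right side is multiplicative in $x$, because $\beta x\cup x'=\beta x'\cup x$. One has $2w=0$, and $w=0$ when $N$ is odd.

\begin{theorem}\label{main2}
For $\SL_N$, and for either choice of each sign, one has

a) $d(a,b)=d(a,\,b\pm a+w)$;

b) $d(a,b)=d(a\pm b+w,\,b)$.
\end{theorem}

The two formulas correspond to the two parabolic generators of the group $\SL_2(\BZ)$ of $S$-duality (compare \cite{VW}). The first comes from the substitution $q\to-q$. The second is harder and follows from the next theorem. Let $\cR=\BC[[\hbar]]$ and $\cK=\BC((\hbar))$, with $q=e^\hbar$. A class $x\in H^1(M;\BZ/N)$ acts on skeins of degree $a$ by the scalar $\be(\la x,a\ra/N)$.

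\begin{theorem}\label{main3}
For $\SL_N$ there is a decomposition $\cS(M,\gb)\otimes\cK=\bigoplus_{c\in\BR/\BZ}V_c$ such that
$$x\cdot V_c=V_{c+\la x,\,w+b\ra/N}\qquad\text{for all }x\in H^1(M;\BZ/N).$$
\end{theorem}

\subsubsection{The method}
In outline, our method resembles the one that L\^e used for two-bridge knots \cite{Le}. One presents the skein module by handle slides, filters it by degree so that it becomes finitely generated, and then transfers information from the classical limit to generic $q$.

Here the classical information is the Chern--Simons invariant, which is locally constant on the character variety. A filtration compactifies that variety, and the points at infinity contribute to the generic skein module. So we need a filtration that survives quantization and at whose boundary the Chern--Simons invariant is still defined and locally constant. We obtain it by slicing each tetrahedron of a triangulation into $N$ plates and using a different cluster of the quantum Grassmannian in each plate.

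Several ingredients are borrowed. The formula for the Chern--Simons invariant is a twisted real form of that of Neumann \cite{Ne} and Garoufalidis--Thurston--Zickert \cite{GTZ}, in the coordinates of \cite{FG}. The compactification is modelled on Lafforgue's \cite{La}. Lemma \ref{hive} is a variant of the propagation of hives in \cite{KTW,HK}. Localizing a skein module by deformation quantization goes back to \cite{GJS}, following \cite{KS}. Section \ref{sign} extends arguments of \cite{Si1,FKL} on the Kauffman bracket at fourth roots of unity.

\subsection{Plan of the paper}
In Section \ref{twisted} we express $\dim\Sk_G(M)$ through the numbers $d(a,b)$. Section \ref{sign} proves Theorem \ref{main2}a. Section \ref{ptolemy} constructs the Chern--Simons invariant of approximate solutions of the Ptolemy equations. Section \ref{plate} studies the skein algebra of a plate, and Section \ref{sliding} builds the skein module of $M$ out of plates. Theorem \ref{main3} is proved in Section \ref{reduction}, and Theorems \ref{main1} and \ref{main2} in the last section.

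\section{Twisted skein modules}\label{twisted}

\subsection{Handle slides}
Let $H$ be a handlebody, given as a union of balls and 1-handles, and put $\cS(H)=\Sk_{\tilde G}(H)$. By semisimplicity one can fuse the strands in each 1-handle. So $\cS(H)$ is the direct sum, over all colorings of the 1-handles by simple objects, of the tensor product of the spaces of invariants in the balls. The same description holds for $\Sk_G(H)$, and for graphs with fixed ends on the boundaries of the balls.

\begin{lemma}\label{slides}
Suppose $M$ is obtained from $H$ by attaching 2-handles with cores $D_j$ and then 3-handles, and suppose $\gb$ misses $H$. Then $\cS(M,\gb)$ is the quotient of $\cS(H)$ by the relations $\Gamma'=(k,D_j\cdot\gb)\,\Gamma$, where $\Gamma'$ is obtained from $\Gamma$ by sliding a strand of degree $k$ over $D_j$. For $\SL_N$ it is enough to slide strands colored by the standard representation $V$.
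\end{lemma}

\begin{proof}
This is the usual general position argument \cite{Pr}. Replace $\gb$ by a homologous cycle in the spine of the handlebody $M\setminus H$. Graphs and small balls can be pushed off this spine. A generic isotopy crosses it finitely many times, and each crossing is a slide. The last statement holds because every simple object is a summand of a tensor power of $V$.
\end{proof}

It follows that the twisted skein module of $\prod\SL_{N_i}$ is the tensor product of those of the factors. Hence
\begin{equation}\label{product}
d(a,b)=\prod_i d(a_i,b_i).
\end{equation}

In the rest of this section and in the next one we use a splitting with one 0-handle and one 3-handle. Let $C_2=\bigoplus\BZ D_j$. For $z\in C_2$ let $\gamma_z$ be the corresponding combination of attaching curves. Every cochain $s\in\Hom(C_2,Z)$ is a cocycle. We write $\cS(M,s)$ for the module twisted by the dual cycle.

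\subsection{Groups that are not simply connected}
A quotient $G$ of $\tilde G$ corresponds to the subgroup $\Lambda\subset Z$ of degrees of its representations. The dual group corresponds to $\Lambda^\perp$.

\begin{proposition}\label{sectors}
One has
$$\dim\Sk_G(M)=\sum_{b\in H_1(M;\Lambda^\perp)}\ \sum_a d(a,b),$$
where $b$ is mapped to $H_1(M;Z)$ and $a$ runs over the image of $H_1(M;\Lambda)$ in $H_1(M;Z)$.
\end{proposition}

\begin{proof}
Let $\tilde\cS$ be the quotient of $\cS(H)$ by the untwisted slides of strands with degree in $\Lambda$. For a homogeneous object $X\ne0$, let $u_j(X)$ be the operator on $\tilde\cS$ that inserts the curve $\partial D_j$, colored by $X$, along $\partial H$ and divides by $\dim_qX$. These operators commute, and $u_j(X\otimes X')=u_j(X)u_j(X')$.

Suppose $\deg X+\deg X'\in\Lambda$, and let $\Gamma'$ result from sliding an $X$-colored strand of $\Gamma$ over $D_j$. Sliding this strand together with a small circle colored $X'$ gives $u_j(X')\Gamma'=\Gamma$. If the strand is itself a small circle, we get $u_j(X)u_j(X')=1$. So $u_j(X)$ depends only on the class of $\deg X$ in $Z/\Lambda$, and $\Gamma'=u_j(X)\Gamma$. Taking joint eigenspaces gives
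$$\tilde\cS=\bigoplus_{s\in\Hom(C_2,\Lambda^\perp)}\cS(M,s).$$

The group $H^1(H;\Lambda^\perp)$ acts on $\cS(H)$ through the grading. By fusion in the 1-handles, its invariants form $\Sk_G(H)$, and the invariant part of the space of relations is spanned by slides of $G$-graphs. So $\Sk_G(M)$ is the invariant part of $\tilde\cS$. The group permutes the summands by adding coboundaries to $s$. The set of orbits is $H^2(M;\Lambda^\perp)=H_1(M;\Lambda^\perp)$, and every stabilizer is $H^1(M;\Lambda^\perp)$. This stabilizer fixes exactly the degrees that vanish in $H_1(M;Z/\Lambda)$, that is, those coming from $H_1(M;\Lambda)$.
\end{proof}

From now until Section \ref{final}, the group is $\SL_N$ and $\zeta=\be(1/N)$.

\section{Changing the sign of $q$}\label{sign}

\subsection{Webs}
Put $v=q^{1/N}$. A \emph{web} is an oriented ribbon graph whose coupons are $N$-valent sinks and sources. By \cite{Si2,Po}, the generic $\SL_N$ skein module is spanned by webs, colored by $V$, subject to four relations:
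\begin{enumerate}
\item[(i)] $v\Gamma_+-v^{-1}\Gamma_-=(q-q^{-1})\Gamma_0$ for a crossing, its reverse and its oriented smoothing;
\item[(ii)] a positive kink is a factor $v^{N^2-1}$;
\item[(iii)] a trivial circle is a factor $[N]=(q^N-q^{-N})/(q-q^{-1})$;
\item[(iv)] a sink followed by a source equals $\sum_{\sigma\in S_N}(-v/q)^{\ell(\sigma)}\sigma_+$, where $\sigma_+$ is the positive permutation braid.
\end{enumerate}
We have rescaled the source to remove a constant from (iv).

Let $\lambda=(-1)^Ne^{-\pi i/N}$ and $\mu=-e^{-\pi i/N}$. Then
$$\lambda^2=\zeta^{-1},\qquad \lambda^N=(-1)^{N-1},\qquad \lambda^{N^2}=\mu^{N^2}=1.$$
For an oriented framed link $L\subset\BR^3$ with $\#L$ components and total writhe $\operatorname{wr}(L)$, put
$$\phi(L)=\lambda^{\operatorname{wr}(L)}(-1)^{(N-1)\#L}.$$
Then $\phi(L_\pm)=\mu^{\pm1}\phi(L_0)$.

For a web $\Gamma\subset\BR^3$, join the sinks to the sources by bands of $N$ parallel strands, and let $\phi(\Gamma)$ be the value on the resulting link. This does not depend on the bands. Indeed, passing a band through a strand changes the writhe by $2N$, twisting a band changes it by $N^2$, and reconnecting two bands amounts to smoothing $N^2$ crossings of the same sign.

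Embed $H$ in $\BR^3$, preserving orientation. Substitution in (i)--(iv) shows that
$$f(v)\,\Gamma\longmapsto f(e^{\pi i/N}v)\,\phi(\Gamma)\,\Gamma$$
multiplies each relation by a nonzero scalar. For (i) and (iv) one uses $e^{\pi i/N}\mu=-1$, and for (ii) one uses $\lambda=e^{\pi i(N^2-1)/N}$. So this map is a semilinear automorphism of $\cS(H)$.

\subsection{The effect on slides}

\begin{proposition}\label{T}
One has $d(a,b)=d(a,b\pm a+w)$ for both signs.
\end{proposition}

\begin{proof}
If $\Gamma'$ is obtained by sliding a strand of $\Gamma$ over $z=\pm D_j$, then
$$\phi(\Gamma')=\phi(\Gamma)\,\lambda^{\lk(\gamma_z,\gamma_z)+2\lk(\Gamma,\gamma_z)}.$$
Here attaching curves are framed by $\partial H$, and $\lk(\Gamma,\gamma_z)$ is defined modulo $N$. Let $E$ be the set of classes in $H_1(H;\BZ/N)$ that map to $a$. For $z\in C_2$ define an operator on functions $\psi:E\to\BC$ by
$$(U_z\psi)(y)=\lambda^{\lk(\gamma_z,\gamma_z)+2\lk(y,\gamma_z)}\,\psi(y+\gamma_z).$$
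One has $U_zU_{z'}=U_{z+z'}$ and $U_{Nz}=1$. Choose a joint eigenvector, $U_z\psi=\zeta^{s_0(z)}\psi$, with $s_0\in\Hom(C_2,\BZ/N)$. It vanishes nowhere, since the translations by the $\gamma_z$ are transitive on $E$.

Compose the automorphism above with $\Gamma\mapsto\psi([\Gamma])\Gamma$. This takes the relation $\Gamma'-\zeta^{s(z)}\Gamma$ to a multiple of $\Gamma'-\zeta^{s(z)-s_0(z)}\Gamma$. So the degree $a$ parts of $\cS(M,s)$ and $\cS(M,s-s_0)$ have the same dimension.

To find the class of $s_0$, let $z$ be a cycle modulo $N$, with Poincar\'e dual $x$. Write $\gamma_z=Ny'+\partial F$ with integral chains $y',F$ in $H$. Then $y'$ is dual to $\pm\beta x$. For any cycle $y$ in $H$, the number $\lk(y,\gamma_z)$ is congruent to $y\cdot F$ modulo $N$, which is $\pm\la x,y\ra$ with a universal sign. Hence
$$\zeta^{s_0(z)}=\lambda^{N\lk(y',\gamma_z)}\,\zeta^{-\lk(y,\gamma_z)}=\zeta^{\la x,\,w\mp a\ra}\qquad(y\in E).$$
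This proves the formula for one sign. The inverse substitution gives the other sign, since $2w=0$.
\end{proof}

\section{Ptolemy coordinates and the Chern--Simons invariant}\label{ptolemy}

\subsection{The twisted Ptolemy equations}
Fix a simplicial triangulation of $M$ and a total order on its vertices. The vertices of a tetrahedron $\Delta$ are called $0,1,2,3$ in increasing order, and $o_\Delta=\pm1$ is its orientation sign. Cochains vanish on degenerate simplices. Fix an integral 2-cocycle $B$.

For a simplex $\sigma$, let $\sigma(n)$ be the set of functions from its vertices to $\BZ_{\ge0}$ with sum $n$. We write $s+ij$ for $s$ increased by 1 at $i$ and by 1 at $j$, and similarly for one or three indices. Let $\cT$ be the union of the sets $\sigma(N)$, without the points supported at a single vertex. For $t\in\cT$ let $i(t)$ be the first vertex of its support. If $\sigma$ has first vertex $\sigma_0$, put
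$$\kappa^\sigma_t=\frac1N\sum_jB_{\sigma_0,i(t),j}\,t_j,\qquad t\in\cT\cap\sigma(N).$$
Then $\kappa^\Delta=\kappa^f$ on the faces $f$ that contain the vertex $0$. On the face $123$ the cocycle condition gives
\begin{equation}\label{kappa}
\kappa^\Delta_t-\kappa^{123}_t=\frac1N\sum_jB_{01j}t_j-B_{012}\,\chi_t,
\end{equation}
where $\chi$ is the indicator function of the edge $23$.

For $c$ in the torus $\BT=(\BC^*)^{\cT}$, put $c^\Delta_t=\be(-\kappa^\Delta_t)c_t$. The \emph{Ptolemy equations} are
\begin{equation}\label{pt}
c^\Delta_{s+03}c^\Delta_{s+12}+c^\Delta_{s+01}c^\Delta_{s+23}=c^\Delta_{s+02}c^\Delta_{s+13},\qquad s\in\Delta(N-2).
\end{equation}
Let $\BT_\varepsilon$ be the set where each equation holds with error less than $\varepsilon$ times the largest modulus of its three terms.

Let $\xi$ be an integral 1-cochain with $\delta\xi=Ny$. It represents a class $x\in H^1(M;\BZ/N)$, and $y$ represents $\beta x$. Put
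$$\eta_t=\frac1N\sum_j\xi_{i(t),j}\,t_j.$$
On a tetrahedron,
\begin{equation}\label{eta}
\eta_t=\frac1N\sum_j\xi_{0j}t_j+n_t,\qquad n_t=-\xi_{0,i(t)}+\sum_jy_{0,i(t),j}\,t_j\in\BZ.
\end{equation}
So multiplication by $\be(\eta)$ preserves $\BT_\varepsilon$.

\begin{proposition}\label{cs}
For small $\varepsilon$ there is a locally constant function $\cs:\BT_\varepsilon\to\BR/\BZ$ such that, for every $\xi$ as above,
$$\cs(\be(\eta)c)=\cs(c)+\frac{\la x,w\ra-\la B\cup x,[M]\ra}N.$$
\end{proposition}

The proof occupies the rest of this section.

\subsection{Some identities}
For $\theta\in\BR^\cT$ and $s\in\Delta(N-2)$ put
$$\alpha_s(\theta)=\theta_{s+03}+\theta_{s+12}-\theta_{s+02}-\theta_{s+13},\qquad
\alpha'_s(\theta)=\theta_{s+01}+\theta_{s+23}-\theta_{s+02}-\theta_{s+13}.$$
These forms vanish on linear functions of $t$. Put
$$\Omega_\Delta=\sum_s\alpha'_s\wedge\alpha_s,\qquad
Q(\theta)=\sum_{\Delta,s}\alpha_s(\theta)\alpha'_s(\theta),\qquad
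\Upsilon(\theta)=\sum_\Delta o_\Delta\Omega_\Delta(\kappa^\Delta,\theta).$$

\begin{lemma}\label{identities}
a) $\sum_\Delta o_\Delta\Omega_\Delta=0$.

b) If $\theta$ is integral, then $\Upsilon(\theta)$ is an integer and $Q(\theta)$ is even.

c) $\Upsilon(\eta)\equiv-\la B\cup x,[M]\ra/N$ and $Q(\eta)/2\equiv\la x,w\ra/N$ modulo $\BZ$.
\end{lemma}

\begin{proof}
Write $[a,b,c]=a\wedge b+b\wedge c+c\wedge a$. For a face $f=ijk$ and any $s$, put $\Omega_{f,s}=[\theta_{s+jk},\theta_{s+ik},\theta_{s+ij}]$. Expanding gives
$$\alpha'_s\wedge\alpha_s=-\sum_i(-1)^i\Omega_{\partial_i\Delta,s}.$$
The terms with $s_i>0$ are grouped in fours, one group for each $u\in\Delta(N-3)$, with $s=u+i$. A group is the alternating sum over the four triangles formed by the points $u+123$, $u+023$, $u+013$, $u+012$, and this sum is zero. Therefore
$$\Omega_\Delta=-\sum_i(-1)^i\Omega_{\partial_i\Delta},\qquad\text{where }\ \Omega_f=\sum_{s\in f(N-2)}\Omega_{f,s}.$$
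This proves a).

It also gives $\Upsilon(\theta)=-\sum o_\Delta\Omega_{123}(\kappa^\Delta-\kappa^{123},\theta)$. Substitute \eqref{kappa}, and let $S_{ij}(\theta)$ be the sum of $\theta$ over the interior points of the edge $ij$. The linear part of \eqref{kappa} contributes to $\Omega_{123}$ the quantity
$$-\tfrac1N\big(S_{23}(B_{013}-B_{012})-S_{13}B_{013}+S_{12}B_{012}\big).$$
This is the coboundary of $ijk\mapsto B_{ijk}S_{jk}/N$, so it sums to zero over $M$. What remains is
$$\Upsilon(\theta)=\sum_\Delta o_\Delta B_{012}\sum_{s\in 23(N-2)}(\theta_{s+13}-\theta_{s+12}).$$
The coefficients are integers. For $\theta=\eta$ the inner sum is $(N-1)(\xi_{13}-\xi_{12})/N$, which is $-\xi_{23}/N$ modulo $\BZ$. This proves both statements about $\Upsilon$.

Let $\theta$ be integral. Modulo 2, $\alpha_s\alpha'_s$ is the sum of $\theta_{s+02}+\theta_{s+13}$ and the twelve products corresponding to the wedge products above. The products cancel in $Q$, just as in a). Consider the coefficient of $\theta_t$ in the remaining linear terms. A point inside a tetrahedron is counted twice, and a point inside a face is counted once from each side. A point inside an edge is counted whenever that edge has position $02$ or $13$. This happens an even number of times, because for a 1-cochain $m$ the expression $m_{02}+m_{13}$ is, modulo 2, the coboundary of $ijk\mapsto m_{ik}$. So $Q(\theta)$ is even.

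Finally, by \eqref{eta} we may compute the contribution of $\Delta$ to $Q(\eta)$ with $n$ in place of $\eta$. Since $n_t=0$ when $t_0>0$, only $s\in123(N-2)$ contribute. For these $\alpha_s(n)=y_{012}-y_{013}$, and the $\alpha'_s(n)$ add up to $S_{23}(n)-S_{13}(n)$. So the contribution is
$$(y_{012}-y_{013})\Big((N-1)(\xi_{01}-\xi_{02})+\tbinom N2(y_{023}-y_{013})\Big).$$
The product $(y_{012}-y_{013})(y_{023}-y_{013})$ is the coboundary of $ijk\mapsto y_{ijk}^2/2$, so its sum over all tetrahedra is even. This settles odd $N$. For even $N$, the cochain $\xi$ is a cocycle modulo 2. Then $(y_{012}-y_{013})(\xi_{01}-\xi_{02})$ differs from $y_{012}\xi_{23}$, modulo 2, by the coboundary of $ijk\mapsto y_{ijk}\xi_{jk}$. Now compare with \eqref{defw}.
\end{proof}

\subsection{The dilogarithm}
Let $\cL\subset\BP^2$ be the line $x_1+x_2=x_3$, with coordinate $z=x_1/x_3$. Consider the triples $(z,\alpha,\alpha')$ with $z\ne0,1,\infty$, in which $2\pi\alpha$ and $2\pi\alpha'$ are arguments of $z$ and $1-z$. Let $\hat\cL$ be their closure in $\cL\times\BR^2$. Its fibers over $0,1,\infty$ are given by $\alpha'\in\BZ$, by $\alpha\in\BZ$, and by $\alpha-\alpha'\in\frac12+\BZ$. Put $X=\log|z|/2\pi$ and $X'=\log|1-z|/2\pi$.

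\begin{lemma}\label{dilog}
There is a continuous function $D:\hat\cL\to\BR/\BZ$ such that
\begin{align*}
D(z,\alpha+m,\alpha'+n)&=D(z,\alpha,\alpha')+\tfrac12(n\alpha-m\alpha'+mn)\qquad(m,n\in\BZ),\\
dD&=\tfrac12(\alpha'd\alpha-\alpha\,d\alpha')-\tfrac12(X'dX-X\,dX').
\end{align*}
On the three special fibers the second formula holds without its last term.
\end{lemma}

\begin{proof}
Let $2\pi a$ be the principal argument of $1-z$, and put
$$D=\frac{\operatorname{Re}\operatorname{Li}_2(z)}{4\pi^2}+\frac12XX'+(\alpha'-a)\alpha-\frac12\alpha\alpha'.$$
Here $\alpha'-a$ is an integer. On the cut $z>1$ so is $\alpha$, hence $D$ is continuous modulo $\BZ$ across the cut. The two formulas follow by direct calculation. The limits of $D$ over $0$, $1$ and $\infty$ are
$$\tfrac12\alpha\alpha',\qquad \tfrac1{24}-\tfrac12\alpha\alpha',\qquad -\tfrac1{24}+\tfrac12a^2+(\alpha'-a)\alpha-\tfrac12\alpha\alpha'.$$
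For the last one we use $\operatorname{Li}_2(z)=-\pi^2/6-\frac12\log^2(-z)+o(1)$. Each limit is continuous modulo $\BZ$ and has the required differential.
\end{proof}

\subsection{Proof of Proposition \ref{cs}}
Map $\BT$ to $\prod_{\Delta,s}\BP^2\times(\BR/\BZ)^\cT$, using the three terms of each equation \eqref{pt} and the arguments of the $c_t$ divided by $2\pi$. Let $E$ be the closure of the image. Let $E_0\subset E$ be the set where every projective coordinate $z_{\Delta,s}$ lies on $\cL$. Both sets are compact.

By the curve selection lemma, each point of $E_0$ is the limit, as $r\to0^+$, of a curve $(h_tr^{m_t})_t$ with $h\in\BT$ and $m\in\BZ^\cT$. In each equation \eqref{pt} at least two terms are dominant along this curve, and $h$ satisfies the equation formed by the dominant terms. So $E_0$ is covered by continuous images of finitely many algebraic subsets of $\BT$, one for each pattern of dominant terms.

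For a point of $E_0$, lift its angles to $\theta\in\BR^\cT$ and put
$$\cs=\sum_{\Delta,s}o_\Delta D\big(z_{\Delta,s},\alpha_s(\theta-\kappa^\Delta),\alpha_s'(\theta-\kappa^\Delta)\big)+\tfrac12\Upsilon(\theta).$$
The arguments lie in $\hat\cL$, by the previous paragraph. Suppose all $\alpha_s(\theta')$ and $\alpha_s'(\theta')$ are integers. By Lemmas \ref{dilog} and \ref{identities}a, replacing $\theta$ by $\theta+\theta'$ adds $\Upsilon(\theta')+\frac12Q(\theta')$ to $\cs$. So by Lemma \ref{identities}b, $\cs$ is a well-defined continuous function on $E_0$. By Lemma \ref{identities}c, it obeys the required rule.

Now let $h$ move along a smooth path in one of the algebraic subsets, and put $\varrho=\log|h|/2\pi$. If an equation has only two dominant terms, then one of $\alpha_s(\varrho)$, $\alpha_s'(\varrho)$ and their difference vanishes identically, so $\alpha'_s(\varrho)\,d\alpha_s(\varrho)-\alpha_s(\varrho)\,d\alpha'_s(\varrho)=0$. Hence Lemma \ref{dilog} gives, for every pattern,
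$$d\cs=\tfrac12\sum_\Delta o_\Delta\big(\Omega_\Delta(\theta,d\theta)-\Omega_\Delta(\varrho,d\varrho)\big)=0.$$
Thus $\cs$ takes finitely many values on $E_0$, and its level sets are disjoint and compact. Choose a metric invariant under the maps $\be(\eta)$, and extend $\cs$ to disjoint neighborhoods of these sets of equal radius. By compactness their union contains the image of $\BT_\varepsilon$ for small $\varepsilon$. \qed

\section{The skein algebra of a plate}\label{plate}

From now on colors are $U_\hbar(\mathfrak{sl}_N)$-modules that are free of finite rank over $\cR$. A bar denotes reduction modulo $\hbar$. The reduced category is the symmetric category of representations of $\SL_N$.

\subsection{Plates and quantum minors}
A \emph{plate} is a thickened square with four \emph{feet} $0,1,2,3$ at its corners. Its algebra is
$$\cO=\bigoplus_{X_0,\dots,X_3\text{ simple}}\Hom(X_0\otimes X_1\otimes X_2\otimes X_3,\mathbf1)\otimes X_0\otimes X_1\otimes X_2\otimes X_3.$$
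An element is a coupon joined to the feet by strands that end in vectors. The product is stacking, with the vectors at each foot tensored together. So left and right multiplication insert a graph along the two sides of the plate. The algebra $\cO$ is free over $\cR$ and is a module algebra over four copies of $U_\hbar(\mathfrak{sl}_N)$. Its reduction is the ring of functions of $(g_0,\dots,g_3)\in\SL_N^4$ that are invariant under simultaneous left multiplication.

Equivalently, $\cO$ is the algebra of invariants in the braided tensor product of four copies of the quantum coordinate ring of $\SL_N$. The braided tensor product of four $N\times N$ quantum matrix algebras, for the $\mathfrak{gl}_N$ braiding, is the $N\times4N$ quantum matrix algebra. Its invariants are generated by the maximal quantum minors \cite{FH}. The $\mathfrak{sl}_N$ braiding differs from the $\mathfrak{gl}_N$ braiding by powers of $v$. So $\cO\otimes\cK$ is obtained from the quantum Grassmannian by twisting the product by powers of $v$ and setting the four block minors equal to 1.

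Let $p_I\in\cO$ be the minor with column set $I$. Its \emph{type} $t(I)\in\Delta(N)$ counts the columns in each of the four blocks. The minors of type $t$ form a basis of the summand $W_t$ of $\cO$ in which $X_i$ is the $t_i$-th exterior power of $V$. Let $I_t$ consist of the first $t_i$ columns of each block $i$.

Two column sets $I,J$ are \emph{weakly separated} if there are no cyclically ordered $i,j,k,l$ with $i,k\in I\setminus J$ and $j,l\in J\setminus I$. A \emph{cluster} is a maximal family of pairwise weakly separated sets. We use the following known facts.
\begin{enumerate}
\item[(G1)] For $i<j<k<l$ outside $S$ one has
$p_{Sik}p_{Sjl}=v^*p_{Sij}p_{Skl}+v^*p_{Sil}p_{Sjk}$,
where $v^*$ stands for some power of $v$. The same holds with the factors of any product reversed. Weakly separated minors commute up to a power of $v$ \cite{LZ,Sc}.
\item[(G2)] Any two clusters are connected by moves that exchange $Sik$ and $Sjl$ in the presence of $Sij$, $Sjk$, $Skl$, $Sil$. Every cluster has $3N^2+1$ members, including the four blocks \cite{OPS}.
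\item[(G3)] Every element of the quantum Grassmannian is a Laurent polynomial in the minors of any cluster \cite{BZ,GL,JKS}.
\end{enumerate}
The $3N^2-3$ minors of a cluster other than the blocks have algebraically independent reductions, by (G3) and a dimension count. So $\cO$ embeds in the quantum torus over $\cR$ that they generate, and the embedding reduces to the classical Laurent expansion.

\subsection{Sections of a tetrahedron}
Define the height of a point by $\hgt(t)=t_1+t_3$. The set $\Delta(N)$ is a union of lines in the direction $(-1,1,-1,1)$, along which the height changes in steps of 2. For $0\le r\le N-1$, let the \emph{section} $C_r$ consist of the point on each line whose height is nearest to $r+\frac12$. Explicitly, $C_r$ contains all points of height $r$ or $r+1$, the higher points with $t_1t_3=0$, and the lower points with $t_0t_2=0$.

Thus $C_0$ is the union of the faces $012$ and $023$, and $C_{N-1}$ is the union of the faces $013$ and $123$. Each point belongs to $C_r$ for a nonempty interval of values of $r$.

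\begin{lemma}\label{cluster}
For each $r$ there is a cluster all of whose members have type in $C_r$.
\end{lemma}

\begin{proof}
Let $t,t'\in C_r$. If $I_t$ and $I_{t'}$ are not weakly separated, then, after exchanging $t$ and $t'$ if necessary, $t'-t$ has signs $(-,+,-,+)$. Then $t_0t_2\ne0$ forces $\hgt(t)\ge r$, and $t'_1t'_3\ne0$ forces $\hgt(t')\le r+1$. This contradicts $\hgt(t')\ge\hgt(t)+2$.

So the $I_t$ with $t\in C_r$ extend to a cluster. Suppose a member $I$ has type outside $C_r$, and let $t\in C_r$ lie on the same line as $t(I)$. Then $t(I)-t$ has alternating signs, so $I$ is not weakly separated from $I_t$. This is impossible.
\end{proof}

For $f:\Delta(N)\to\BZ$ and $s\in\Delta(N-2)$ consider the conditions
\begin{align*}
\Rh(s;a;b,c):\quad&f(s+aa)+f(s+bc)\le f(s+ab)+f(s+ac),\\
\Oc(s):\quad&f(s+02)+f(s+13)=\max\{f(s+01)+f(s+23),\ f(s+03)+f(s+12)\}.
\end{align*}

\begin{lemma}\label{hive}
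If $\omega$ satisfies all the inequalities $\Rh$, then there is a function $f$, equal to $\omega$ on $C_r$, that satisfies all the conditions $\Rh$ and $\Oc$.
\end{lemma}

\begin{proof}
The equations $\Oc$ extend $\omega|_{C_r}$ uniquely, upward and downward. It is enough to check $\Rh$ for distinct $a,b,c$, because $\Rh(s;a;b,b)$ is the sum of $\Rh(s;a;b,d)$ and $\Rh(s;b;a,d)$. The four points of an inequality all have height $\ge r$ or all have height $\le r+1$. The two cases are exchanged by a cyclic shift of the indices, so we treat the first.

We use induction on the largest height $m$ of the four points. If $m\le r+1$, they lie in $C_r$. Let $m\ge r+2$. Up to the exchanges $0\leftrightarrow2$ and $1\leftrightarrow3$ there are four kinds of inequality.

(1) $\Rh(s;0;1,3)$ follows from $\Oc(s)$ and the lower inequalities $\Rh(s;0;2,3)$ and $\Rh(s;0;1,2)$.

(2) Consider $\Rh(s;1;0,2)$. If $s_3=0$, its points lie in $C_r$. Otherwise write $s=u+3$. It then follows from $\Oc(u+1)$ and the lower inequalities $\Rh(u+0;1;2,3)$ and $\Rh(u+2;1;0,3)$.

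(3) $\Rh(s;1;0,3)$ is the sum of $\Rh(s;1;0,2)$, proved in (2), and the inequality $f(s+03)+f(s+12)\le f(s+02)+f(s+13)$ given by $\Oc(s)$.

(4) Consider $\Rh(s;0;1,2)$. If $s_3=0$, its points lie in $C_r$. Otherwise write $s=u+3$. It is then the sum of $\Rh(u+2;0;1,3)$, proved in (1), and the inequality $f(u+003)+f(u+012)\le f(u+002)+f(u+013)$ given by $\Oc(u+0)$.
\end{proof}

\subsection{Degree functions}
Take finitely many plates, each with a chosen section. Let $\cN$ be the tensor product of their algebras, and let $Y$ be the smooth affine variety with coordinate ring $\bar\cN$. Let $U$ be the tensor product of the copies of $U_\hbar(\mathfrak{sl}_N)$ at all the feet. Let $\cJ$ be the set of pairs $j$ consisting of a plate and a non-vertex point $t$ of its section, and let $W_j\subset\cN$ be the corresponding copy of $W_t$.

An \emph{arc} is a point $y$ of $Y$ with coordinates in $\BC((\varpi))$. Let $\omega_j(y)$ be the largest order of pole at $y$ of a function in $\bar W_j$.

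\begin{proposition}\label{degree}
For every arc $y$, the numbers $\omega_j=\omega_j(y)$ are nonnegative. There is a function $\deg_y:\cN\otimes\cK\to\BZ\cup\{-\infty\}$, whose sublevel sets are $\cK$-subspaces, with the following properties.

a) $\deg_y(ab)=\deg_ya+\deg_yb$.

b) $\deg_y\le\omega_j$ on $W_j$. For fixed $a$, $\deg_ya$ is at most a constant times $\max_j\omega_j$, uniformly in $y$.

c) If $\deg_y\le n$ on a $U$-submodule $E\subset\cN$, then the reduction of every element of $E$ has a pole of order at most $n$ at $y$.
\end{proposition}

\begin{proof}
In each plate define $\omega(t)$ as above for all $t\in\Delta(N)$. It is finite, because generic flags are in general position, and it is 0 at the vertices. Let $y'$ be the translate of $y$ by a generic element of the product of the groups $\SL_N(\BC)$ at the feet. Then every minor $\bar p_I$ has a pole of order exactly $\omega(t(I))$ at $y'$.

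The classical relation (G1), with two of the indices in block $a$, shows that $\omega$ satisfies all $\Rh(s;a;b,c)$. Taking $b=c$, we see that $\omega$ is concave along every line parallel to an edge. Hence $\omega\ge0$.

In each plate choose a cluster as in Lemma \ref{cluster}, independently of $y$. Give its members the degrees $\omega(t(I))$. Let $\deg_y$ be the largest degree of a monomial in the Laurent expansion. Then a) and the second half of b) are clear.

For c), the image of $E$ in $\bar\cN$ is stable under the groups $\SL_N(\BC)$, so we may evaluate at $y'$ instead of $y$. There every Laurent monomial has a pole of order equal to its degree.

It remains to find the degrees of all the minors in a plate. Let $f$ be given by Lemma \ref{hive}, and put $F(I)=f(t(I))$. For $i<j<k<l$ one has
$$F(Sik)+F(Sjl)=\max\{F(Sij)+F(Skl),\ F(Sil)+F(Sjk)\}.$$
This is $\Oc$ if the four indices lie in different blocks. Otherwise one entry of the maximum equals the left side, and the other is bounded by it because of $\Rh$.

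Refine the degree to a total order on Laurent monomials that is compatible with multiplication. We claim that $p_I$ has degree $F(I)$ and that its leading coefficient is an element of $\cR$ with positive constant term. This holds on the chosen cluster. It is preserved by the moves of (G2), since the leading terms on the right side of (G1) cannot cancel. Every $I$ belongs to some cluster, so the claim holds for all $I$. As $f=\omega$ on the section, b) follows.
\end{proof}

\subsection{The filtration}
For a lattice polytope $P\subset\BR_{\ge0}^\cJ$, possibly a single point $k$, put
$$\cN(P)=\Big\{a\in\cN\ \Big|\ \deg_y(ua)\le\max_{k\in P}\,k\cdot\omega(y)\ \text{ for all }u\in U\text{ and all arcs }y\Big\}.$$
This is a $U$-submodule containing 1. It is saturated, so its reduction $\bar\cN(P)$ is a subspace of $\bar\cN$. One has $\cN(P)\cN(P')\subset\cN(P+P')$ and $W_j\subset\cN(e_j)$, where $e_j$ is the $j$-th basis vector.

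\begin{lemma}\label{finite}
The algebras $\bigoplus_{k\in\BZ_{\ge0}^\cJ}\bar\cN(k)$ and $\bigoplus_{n\ge0}\bar\cN(nP)$ are finitely generated domains. The second is a finite module over the subalgebra generated in degree 1 by the spaces $\bar W^k=\prod_j\bar W_j^{k_j}$, where $k$ is a vertex of $P$. Each $\cN(P)$ is free of finite rank over $\cR$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_m$ span the spaces $\bar W^k$, where $k$ runs over the vertices of $P$, and let $a\in\bar\cN(P)$. By Proposition \ref{degree}c, along no arc does $a$ have a pole of higher order than all the $g_i$. So the closure of the image of $(a:g_1:\dots:g_m)$ misses the point $(1:0:\dots:0)$. Thus $a$ satisfies a monic equation that is homogeneous in $a$ and the $g_i$.

Apply this to $nP$ and to single points. It shows that each of the two algebras is integral over a finitely generated subalgebra. Each lies in a finitely generated field, so it is finite over that subalgebra, by finiteness of integral closure. In particular $\bar\cN(P)$ has finite dimension. Since $\cN(P)$ is a saturated submodule of a free module, the last statement follows.
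\end{proof}

\section{From plates to $M$ through sliding}\label{sliding}

\subsection{The handlebody}
Let $M'$ be the barycentric subdivision of our triangulation. Take a small ball around each vertex of $M$. In each tetrahedron $\Delta$, the four edges of $M'$ joining the barycenter to the vertices thicken to a plate whose feet lie on the balls.

Suppose $f$ is a common face of $\Delta$ and $\Delta'$. The six triangles $(\Delta,f,i)$ and $(\Delta',f,i)$ of $M'$, where $i$ is a vertex of $f$, thicken to a prism joining the two plates. The prisms of the faces $012$ and $023$ are attached to one side of the plate of $\Delta$, and those of $013$ and $123$ to the other side. The rest of $M$ consists of one ball for each edge.

Now slice the plate of $\Delta$ into $N$ parallel plates, separated by $N-1$ thin layers. Number the plates $r=0,\dots,N-1$, starting from the side of $012$ and $023$, and give the plate $r$ the section $C_r$. This defines $\cN$, $Y$ and $\cJ$. We write the elements of $\cJ$ as $(\Delta,r,t)$.

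Let $H$ be the union of the vertex balls and all these plates. The layers and the prisms are called \emph{gaps}. Adding a gap to $H$ amounts to attaching 2-handles, each of which is the product of an interval and an arc between consecutive feet. So Lemma \ref{slides} applies to $H$.

\subsection{The twisting cycle}
Pull $B$ back by the simplicial map $M'\to M$ that sends each barycenter to the first vertex of its simplex. Let $\gb$ be the dual cycle of the pullback, reduced modulo $N$. It misses the thin plates and layers. Every class in $H_1(M;\BZ/N)$ arises in this way, since it lifts to an integral class.

Consider a three-legged graph whose legs have degrees $t_i$. Moving its center from the barycenter of $\Delta$ to that of $f$ sweeps out the triangles $(\Delta,f,i)$. By \eqref{kappa} the resulting factor is $\be(\pm(\kappa^\Delta_t-\kappa^f_t))$, with a universal sign. We orient $\gb$ so that the graph in $\Delta$, multiplied by $\be(\kappa^\Delta_t)$, equals the graph in $f$, multiplied by $\be(\kappa^f_t)$.

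\subsection{The relations}
On each vertex ball arrange the feet in a row. Then $\cS(H)\otimes\cK$ is the subspace of $\cN\otimes\cK$ invariant under the diagonal quantum group at every vertex. The equivariant projection onto this subspace gives a surjection
$$\Psi:\cN\otimes\cK\longrightarrow\cS(M,\gb)\otimes\cK.$$

Let a strand colored by an exterior power of $V$ cross over or under all the strands at one foot. The matrix entries of this crossing are operators on $\cN$ that come from $U$. Let $\cU_m$ be the $\cR$-span of the products of at most $m$ such entries. The $R$-matrix is the identity modulo $\hbar$. So each entry acts as 0 or 1 modulo $\hbar$, and the Yang--Baxter equation gives
\begin{equation}\label{YB}
[\cU_m,\cU_{m'}]\subset\hbar\,\cU_{m+m'}.
\end{equation}
The coproduct of an entry is a sum of tensor products of entries. Write $L_a$ and $R_a$ for left and right multiplication by $a\in\cN$.

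Consider the following \emph{classical relations}, which are polynomials in variables $c_j$, $j\in\cJ$:
\begin{enumerate}
\item[(R1)] $c_{\Delta,r,t}-c_{\Delta,r+1,t}$, for $t\in C_r\cap C_{r+1}$;
\item[(R2)] $\be(\kappa_t^\Delta)c_{\Delta,r,t}-\be(\kappa_t^{\Delta'})c_{\Delta',r',t}$, where the two plates adjoin the prism of a face that contains $t$;
\item[(R3)] $c_{\Delta,r,s+03}\,c_{\Delta,r+1,s+12}+c_{\Delta,r,s+01}\,c_{\Delta,r+1,s+23}-c_{\Delta,r,s+02}\,c_{\Delta,r+1,s+13}$, for $\hgt(s)=r$.
\end{enumerate}
A \emph{decoration} $g$ assigns an element of $\SL_N(\BC)$ to each vertex of $M$. Let $c_j^g\in\bar W_j$ be the minor $\bar p_{I_t}$ in the plate of $j$, translated at each foot by the element assigned to its vertex. The four vertices of a tetrahedron are distinct, so the functions $c^g_j$ span $\bar W_j$ as $g$ varies.

\begin{lemma}\label{relations}
There is an integer $m$ with the following properties.

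a) For every classical relation $\rho$ and every decoration $g$ there is an operator $\hat\rho$ on $\cN$ such that $\Psi\hat\rho=0$ and $\hat\rho$ reduces to multiplication by $\rho(c^g)$. It is a sum of terms $L_aR_bu$ with $u\in\cU_m$, $a\in\cN(k)$ and $b\in\cN(k')$, where $k+k'$ is an exponent of $\rho$.

b) The kernel of $\Psi$ is spanned by the images of operators that are annihilated by $\Psi$ and are sums of terms $L_au$ and $R_au$, with $u\in\cU_m$ and $a\in\cR+\sum_jW_j$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a graph in a gap, with legs ending on the vertex balls and carrying vectors. On each of these balls fix a framed path from the gap to the beginning of the row of feet. Given $n\in\cN$, extend the legs along these paths, tensor their vectors with those of $n$, and project onto invariants at each vertex. This defines a skein $\Gamma\star n$ in $M$.

Let $\Gamma$ be a single coupon of type $t$, and push it into one of the two adjacent plates. Its legs then enter the rows next to the feet of that plate. They are joined to the beginnings of the rows by braids, in which each leg crosses other feet a bounded number of times. Braidings commute with the projection onto invariants. Hence
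$$\Gamma\star n=\Psi\Big(\sum L_au\,n\Big)\qquad\text{or}\qquad\Gamma\star n=\Psi\Big(\sum R_au\,n\Big),$$
up to the twisting factor, according to the side of the plate. Here $a$ lies in the copy of $W_t$ in that plate, and $u\in\cU_m$. Modulo $\hbar$ all braidings and framings are trivial, so this operator reduces to multiplication by the corresponding determinant. The difference of the two ways of pushing $\Gamma$ gives a) for (R1) and (R2).

For (R3), a layer is itself a plate, with algebra $\cO$. Consider the elements of
$$(W_{s+03}\otimes W_{s+12})\oplus(W_{s+01}\otimes W_{s+23})\oplus(W_{s+02}\otimes W_{s+13})$$
whose product is zero when the first factor is stacked on the side of the plate $r$. They form a saturated submodule for the four quantum groups. By (G1) its reduction contains the classical relation for the trivial decoration, hence for every decoration. Place such an element in the layer. Its $\star$-product with any $n$ is zero. Now push the first factors into the plate $r$ and the second factors into the plate $r+1$. One of these gives a left multiplication and the other a right multiplication, and we obtain $\hat\rho$.

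For b), at each vertex take the entries of the crossing over or under the whole row of feet, and subtract their counits. The entries generate the diagonal quantum group over $\cK$, so the images of these operators span the kernel of the projection onto $\cS(H)\otimes\cK$.

By Lemma \ref{slides} it remains to consider the slide of a $V$-colored strand over one of our 2-handles. After an isotopy in $H$, the slide moves an arc $\Gamma$ between consecutive feet from one side of a gap to the other. Fuse the rest of the graph in the 1-handles. It becomes an invariant tensor, built from elements of $\cN$ and vectors at the two ends of $\Gamma$. So the slide relation is a sum of differences of the two expressions for $\Gamma\star n$ found above. The type of $\Gamma$ has entries $1$ and $N-1$ at consecutive feet of the gap, so it lies in the sections of both plates.
\end{proof}

\section{Reduction to $q=1$}\label{reduction}

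\subsection{A decomposition principle}

\begin{proposition}\label{local}
Let $\cA=\bigoplus_{n\ge0}\cA_n$ be a graded $\cR$-algebra with $\cA_0=\cR$. Let $\cF$ be a graded left $\cA$-module and $I$ a graded right ideal. Assume that all $\cA_n$, $\cA_n/I_n$ and $\cF_n$ are free of finite rank. Assume also that $\bar\cA$ is commutative and finitely generated, and that $\bar\cF$ is a finite $\bar\cA$-module. Let $\cZ\subset\Proj\bar\cA$ be the support of $\bar\cF/\bar I\bar\cF$.

Then for all large $n$ the module $(\cF/I\cF)_n$ is a direct sum of submodules indexed by the connected components of $\cZ$. The decomposition is compatible with multiplication by central homogeneous elements of $\cA$, and with automorphisms of the triple $(\cA,\cF,I)$.
\end{proposition}

\begin{proof}
Lift homogeneous generators of $\bar\cA/\bar I$, and use Nakayama's lemma in each degree. This gives a surjection onto $\cA/I$ from a finite free graded right module. Its kernel is free over $\cR$ in each degree, and its reduction is finitely generated because $\bar\cA$ is Noetherian. Repeating the step, we get a resolution of $\cA/I$ by finite free graded modules that remains a resolution modulo $\hbar$.

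Tensor this resolution with $\cF$ to get a complex $E_\bullet$. Its terms are finite sums of shifts of $\cF$, its differentials are matrices over $\cA$, and $H_0(E_\bullet)=\cF/I\cF$. The homology of $\bar E_\bullet$ is $\operatorname{Tor}^{\bar\cA}(\bar\cA/\bar I,\bar\cF)$, which is supported on $\cZ$.

Fix $k\ge1$. In $\cA/\hbar^k$ the $k$-th power of every inner derivation vanishes. Hence every multiplicative set satisfies the Ore conditions on both sides (compare \cite{Ka}). For a basic open set of $X=\Proj\bar\cA$, invert the homogeneous elements whose reductions vanish nowhere on it, and take the part of degree $n$. This defines an exact functor from graded $\cA/\hbar^k$-modules to sheaves on $X$, and it is the usual one on modules killed by $\hbar$. The matrices act on the localizations. So $E_\bullet/\hbar^k$ gives a complex of sheaves $\cC_\bullet$, filtered by $k$ copies of the complex associated with $\bar E_\bullet$. In particular $\cC_\bullet$ is exact outside $\cZ$.

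By Serre's theorem and this filtration, there is an $n_0$, \emph{independent of $k$}, such that for $n\ge n_0$ and $j\le\dim X+1$ the sheaf $\cC_j$ has no higher cohomology and its global sections are $(E_j)_n/\hbar^k$. Sheaf cohomology on $X$ vanishes above degree $\dim X$. So the hypercohomology spectral sequence gives
$$(\cF/I\cF)_n/\hbar^k=\mathbb H^0(X,\cC_\bullet)=\mathbb H^0(\cZ,\cC_\bullet|_\cZ).$$
The last group is a direct sum over the components of $\cZ$. Now pass to the inverse limit over $k$, using that $(\cF/I\cF)_n$ is finitely generated over $\cR$.

Central elements act on the complexes of sheaves. An automorphism lifts to the resolution, and hence to a map of these complexes that covers its action on $X$. This proves the compatibilities.
\end{proof}

\subsection{The algebra of operators}
For a classical relation $\rho$, let $P_\rho$ be the convex hull of its exponents. Let $P$ be the Minkowski sum of all the $P_\rho$ and the simplex with vertices $0$ and $e_j$, $j\in\cJ$. With $m$ as in Lemma \ref{relations}, define
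$$\cF_n=\cN(nP),\qquad
\cA_n=\sum_{k+k'\in nP}L_{\cN(k)}\,R_{\cN(k')}\,\cU_{mn}\ \subset\ \operatorname{End}_\cR(\cN),$$
where $k,k'\in\BZ_{\ge0}^\cJ$. Let $I_n$ be the set of $A\in\cA_n$ with $\Psi A=0$.

\begin{lemma}\label{hyp}
The triple $(\cA,\cF,I)$ satisfies the hypotheses of Proposition \ref{local}. The identity operator is a central element $\tau\in\cA_1$, and the direct limit of the spaces $(\cF/I\cF)_n\otimes\cK$ under $\tau$ is $\cS(M,\gb)\otimes\cK$.
\end{lemma}

\begin{proof}
Since $\bar\cN$ is commutative and the filtration is saturated, one has
$$[\cN(k),\cN(k')]\subset\hbar\,\cN(k+k').$$
The coproduct formula for the entries shows that $[u,L_a]\in\hbar L_{\cN(k)}\cU_l$ for $u\in\cU_l$ and $a\in\cN(k)$, and likewise for $R_a$. Together with \eqref{YB}, this shows that $\cA$ is a graded algebra and that $\bar\cA$ is commutative. Clearly $\cF$ is an $\cA$-module and $I$ is a right ideal. All the graded pieces in question are finitely generated and torsion free, hence free. Also $\cA_0=\cR$, since $\bar\cN(0)=\BC$ by Lemma \ref{finite}.

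The commutative algebra $\bigoplus_{k,k',n}\bar\cN(k)\otimes\bar\cN(k')\otimes\bar\cU_{mn}$ is finitely generated, by Lemma \ref{finite}. By Gordan's lemma, so is its part in the rational polyhedral cone $k+k'\in nP$. This part maps onto $\bar\cA$.

Each element of $\bar\cA$ acts on $\bar\cF$ as multiplication by a function. So the image of $\bar\cA$ is a graded subring $\cB$ of the domain $\bar\cF$. It contains $\bar W^k$ in degree $n$ for every lattice point $k\in nP$. Hence $\bar\cF$ is finite over $\cB$, by Lemma \ref{finite}.

Finally, the support function of $P$ at $\omega(y)$ is at least $\max_j\omega_j(y)$, and $U$ acts locally finitely. So $\bigcup\cF_n=\cN$, by Proposition \ref{degree}b. For the same reason every operator of Lemma \ref{relations}b lies in some $I_n$. This identifies the direct limit.
\end{proof}

Let $\xi$ represent $x\in H^1(M;\BZ/N)$, as in Section \ref{ptolemy}. In each plate of $\Delta$, multiply the summand with colors $X_i$ by $\prod_i\zeta^{\xi_{0i}\deg X_i}$. This is an automorphism $\sigma_\xi$ of $\cN$ that commutes with $U$ and induces the action of $x$ on $\cS(M,\gb)$. By \eqref{eta} it multiplies $W_{\Delta,r,t}$ by $\be(\eta_t)$. It therefore preserves all the functions $\deg_y$, and it is an automorphism of $(\cA,\cF,I)$. We use the same symbol for the map of $\cZ$ whose pullback on functions is $\sigma_\xi$.

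\subsection{The Chern--Simons invariant on the support}

\begin{proposition}\label{support}
There is a function $\cs:\cZ\to\BR/\BZ$, constant on each connected component, such that
$$\cs(\sigma_\xi z)=\cs(z)+\frac{\la x,w\ra-\la B\cup x,[M]\ra}N.$$
\end{proposition}

\begin{proof}
We work with complex points. Connected components are the same in the Zariski and the classical topology.

Let $X_P$ be the normal projective toric variety of $P$, with torus $(\BC^*)^\cJ$. Since $P_\rho$ is a Minkowski summand of $P$, the monomials of $\rho$ define a morphism from $X_P$ to $\BP^1$ or $\BP^2$. Let $\cZ_P\subset X_P$ be the set where all these morphisms land in the hyperplanes $\rho=0$. It is cut out by the degree 1 elements $\rho\,c^k$, where $k$ is a vertex of the sum $P'_\rho$ of the other summands.

For each $t\in\cT$ choose one index $(\Delta,r,t)\in\cJ$, and put $c_t=\be(\kappa^\Delta_t)c_{\Delta,r,t}$. This defines a map $(\BC^*)^\cJ\to\BT$. Any two indices with the same $t$ are connected by relations (R1) and (R2). Every equation \eqref{pt} occurs as a relation (R3). So a small neighborhood of a point of $\cZ_P$ meets the torus in a set that maps into $\BT_\varepsilon$. Since $X_P$ is normal, there are arbitrarily small neighborhoods that meet the torus in a connected set. Thus Proposition \ref{cs} defines a locally constant function $\cs$ on $\cZ_P$, with the required transformation rule.

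The support $\cZ$ lies in $\Proj\cB$, where it is contained in the zero set of the image of $\bar I$. For a decoration $g$, the substitution $c_j\mapsto c_j^g$ maps the homogeneous coordinate ring of $X_P$ to $\cB$. These substitutions define a morphism $(z,g)\mapsto\Phi_g(z)\in X_P$ on the open set $O$ of pairs for which some $(c^g)^k\in\cB_1$, with $k$ a vertex of $P$, does not vanish at $z$.

For every $z\in\Proj\cB$ there is a $g$ with $(z,g)\in O$. Indeed, $Y$ has dense image in $\Proj\cB$, so $z$ is the limit of an arc $y$. For generic $g$, every $c_j^g$ has a pole of order $\omega_j(y)$ at $y$. Choose a vertex $k$ of $P$ that maximizes $k\cdot\omega(y)$. By Proposition \ref{degree}c, no element of $\cB_n$ has a pole of higher order than $(c^g)^{nk}$. So $(c^g)^k$ does not vanish at $z$.

Next let $z\in\cZ$ and $(z,g)\in O$. Let $k$ be a vertex of $P'_\rho$, and lift $(c^g)^k$ to $a\in\cN(k)$. By Lemma \ref{relations}a the operator $\hat\rho L_a$ lies in $I_1$, and its image in $\cB_1$ is $\rho(c^g)(c^g)^k$. So this element vanishes at $z$. Hence $\Phi_g(z)\in\cZ_P$.

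The function $\cs(\Phi_g(z))$ is therefore locally constant on the part of $O$ that lies over $\cZ$. The projection of this part to $\cZ$ is open. Its fibers are nonempty Zariski open subsets of a connected group, so they are connected. Thus the function descends to a locally constant function on $\cZ$. It has the required rule because $\Phi_g(\sigma_\xi z)=\be(\eta)\Phi_g(z)$.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
Apply Proposition \ref{local}, as Lemma \ref{hyp} allows. Group together the summands whose components have the same value $c$ of $\cs$, tensor with $\cK$, and pass to the direct limit. We obtain a decomposition $\cS(M,\gb)\otimes\cK=\bigoplus V_c$.

The class $b$ is Poincar\'e dual to $\pm B$. So by Proposition \ref{support}, the action of $x$ shifts the index $c$ by $\la x,w\pm b\ra/N$, with a sign independent of $x$. Since $2w=0$, we may replace $c$ by $-c$, if necessary, to make the sign positive. \qed

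\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{final}

\subsection{Proof of Theorem \ref{main2}}
(a) is Proposition \ref{T}.

(b) Let $\Theta$ be the automorphism of $\cS(M,\gb)\otimes\cK$ that acts on $V_c$ by the scalar $\be(c)$. By Theorem \ref{main3},
$$\Theta\circ x=\zeta^{\la x,\,w+b\ra}\;x\circ\Theta\qquad\text{for all }x\in H^1(M;\BZ/N).$$
The graded pieces are the joint eigenspaces of the operators $x$. So $\Theta$ and $\Theta^{-1}$ map the part of degree $a$ isomorphically onto the parts of degrees $a-b+w$ and $a+b+w$. Extending scalars to $\cK$ does not change dimensions. \qed

\subsection{Proof of Theorem \ref{main1}}
(b) For $\SL_N$, apply parts a), b) and a) of Theorem \ref{main2} in turn:
$$d(a,b)=d(a,\,a+b+w)=d(-b,\,a+b+w)=d(-b,\,a).$$
The general case follows from \eqref{product}.

(a) Let $G$ correspond to $\Lambda\subset Z$. Let $I_\Lambda$ and $K_\Lambda$ be the image and the kernel of $H_1(M;\Lambda)\to H_1(M;Z)$. Proposition \ref{sectors} gives
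$$\dim\Sk_G(M)=|K_{\Lambda^\perp}|\sum_{a\in I_\Lambda,\ b\in I_{\Lambda^\perp}}d(a,b),\qquad
\dim\Sk_{{}^LG}(M)=|K_\Lambda|\sum_{a\in I_{\Lambda^\perp},\ b\in I_\Lambda}d(a,b).$$
The two sums are equal by part b).

By the long exact sequence, $K_\Lambda$ is the cokernel of $H_2(M;Z)\to H_2(M;Z/\Lambda)$. By Poincar\'e duality this is the cokernel of $H^1(M;Z)\to H^1(M;Z/\Lambda)$. The character group of $Z/\Lambda$ is $\Lambda^\perp$, so this cokernel is the character group of $K_{\Lambda^\perp}$. Hence $|K_\Lambda|=|K_{\Lambda^\perp}|$, and the two dimensions agree. \qed

\end{document}
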